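\documentclass[a4paper,12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spec}{\mathrm{Spec}\,}

\begin{document}

\title{Homologically infinite actions of lattices on manifolds and the
topological Zimmer program}
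\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a subgroup of finite index in $\SL_n(\Z)$ $(n\geq 3)$ and $M$
a compact connected manifold of dimension less than $n$. We show that every
action of $\Gamma$ on $M$ by homeomorphisms has finite image on $H_1(M;\Z)$.
The same is true for every higher-rank lattice, with a dimension bound that is
sharp for each lattice, and even for actions defined only up to homotopy. No
torsion elements are used. The proof rests on a rigidity theorem in
commutative algebra: a reflexive module over a Laurent polynomial ring, which
is equivariant under a strongly irreducible action of such a lattice, is free.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a \emph{higher-rank lattice}, that is, an irreducible lattice
in a connected semisimple Lie group with finite center, no compact factors and
real rank at least two. Zimmer's program predicts that an action of $\Gamma$
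on a compact manifold of small dimension has finite image. For a finite-index
subgroup of $\SL_n(\Z)$, small means less than $n-1$ (cf. \cite{fi,ye3}).
Brown, Fisher and Hurtado \cite{bfh1,bfh2} prove this for smooth actions of
these groups and of many other lattices. For homeomorphisms the prediction
holds in dimension one, by Witte \cite{wi} and Deroin and Hurtado \cite{dh}.
In higher dimensions most results depend on finite subgroups. Bridson and
Vogtmann \cite{bv} treat spheres and acyclic manifolds. Ye treats orientable
manifolds whose Euler characteristic is prime to $2$ or to $3$ in \cite{ye2},
and homologically trivial actions on simply connected $4$-manifolds in
\cite{ye1}. These arguments are lost on passing to a torsion-free subgroup of
finite index.

Here we study the actions that are visible in homology, for all higher-rank
lattices and all compact manifolds. A \emph{homotopy action} of a group on a
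space $X$ is a homomorphism to the group $\mathcal{E}(X)$ of homotopy classes
of self-homotopy equivalences of $X$. Let $N(\Gamma)$ be the least $N$ such
that some finite-index subgroup of $\Gamma$ has a homomorphism to $\GL_N(\Z)$
with infinite image. Our main result is the conclusion of Zimmer's conjecture
on the first homology group.

\begin{theorem}
\label{main}Let $\Gamma$ be a higher-rank lattice and $M$ a compact connected
topological manifold with $\dim M<N(\Gamma)$. For any action of $\Gamma$ on
$M$ by homeomorphisms, and more generally for any homotopy action, the image
of $\Gamma$ in $\Aut(H_1(M;\Z))$ is finite. In particular, this holds when
$\Gamma$ has finite index in $\SL_n(\Z)$ $(n\geq 3)$ and $\dim M<n$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(i)] The bound is sharp for every commensurability class, because a
finite-index subgroup of $\Gamma$ acts linearly on the torus $T^{N(\Gamma)}$
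with infinite image on $H_1$.

\item[(ii)] By superrigidity, $N(\Gamma)$ is at least the minimal dimension of
a non-trivial real representation of the ambient Lie algebra. So the theorem
covers the whole range of Zimmer's conjecture, and often much more. If $\OO_K$
is the ring of integers of a totally real field $K$, then $\SL_n(\OO_K)$
$(n\geq 3)$ acts faithfully on $S^{n-1}$, while $N(\SL_n(\OO_K))=n[K:\Q]$.

\item[(iii)] We do not prove that the action itself is finite. For homotopy
actions, Theorem \ref{main} has no analogue in degree two, since $\GL_n(\Z)$
is the group $\mathcal{E}$ of a wedge of $n$ two-spheres. It has no analogue
for $\Aut(F_n)$ either, since this group has a homotopy action on a wedge of
circles.
\end{enumerate}
\end{remark}

Little is needed about the lattice. Following \cite{blmm}, we call a finitely
generated group \emph{superrigid} if there is a uniform bound on the dimensions
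of the Zariski closures of its finite-dimensional representations. We require
this only for representations over $\Q$. Higher-rank lattices are superrigid.
So are the lattices in $\mathrm{Sp}(m,1)$ $(m\geq2)$ and $F_4^{(-20)}$, by the
work of Corlette and Gromov--Schoen (see \cite{bl}). A representation over
$\Q$ is \emph{strongly irreducible} if its restriction to each finite-index
subgroup is irreducible.

\begin{theorem}
\label{complex}Let $\Gamma$ be a superrigid group with a homotopy action on a
connected finite CW complex $X$. Suppose that $H^1(X;\Q)$ has a strongly
irreducible subrepresentation of dimension $N\geq 2$. Then $\dim X\geq N-1$.
If $X$ is homotopy equivalent to a manifold $M$, then $\dim M\geq N$.
\end{theorem}

Equality holds for the torus $T^N$ in the second inequality. It holds in the
first for the $(N-1)$-skeleton of $T^N$, which is homotopy equivalent to
$T^N\setminus\{0\}$. There is also a consequence for automorphism groups.

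\begin{corollary}
\label{aut}Let $\Gamma$ be a higher-rank lattice and $\pi$ a virtually
residually torsion-free nilpotent group. Suppose that $\pi$ has a finite
classifying space of dimension less than $N(\Gamma)-1$, or is the fundamental
group of a compact aspherical manifold of dimension less than $N(\Gamma)$.
Then every homomorphism $\Gamma\rightarrow\Aut(\pi)$ has finite image.
\end{corollary}

We deduce Theorem \ref{complex} by applying the next result to the homology of
a free abelian cover of $X$.

\begin{theorem}
\label{free}Let a superrigid group $E$ act on $\Lambda=\Z^N$ $(N\geq 2)$, so
that $\Lambda\otimes\Q$ is strongly irreducible. Then every finitely generated
reflexive $\Q[\Lambda]$-module with a semilinear action of $E$ is free.
\end{theorem}

\begin{remark}
The augmentation ideal shows that reflexivity is needed. Superrigidity is
needed too. The group $\Aut(F_N)$ acts semilinearly on $H_1([F_N,F_N];\Q)$.
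This module is a second syzygy of $\Q$, so it is reflexive, and it is not
projective when $N\geq 3$.
\end{remark}

Statements like Theorem \ref{main} were known for particular classes of
spaces: surfaces (Kaimanovich--Masur \cite{km}, Farb--Masur \cite{fm}), graphs
(Bridson--Wade \cite{bw}) and classifying spaces of right-angled Artin groups
(Wade \cite{wa}). The closest work is that of Farb and Shalen \cite{fs} on
homologically infinite actions on $3$-manifolds. Each of these uses the
structure theory of the spaces concerned. Under hyperbolicity and lifting
hypotheses, Brown, Rodriguez Hertz and Wang \cite{brw} construct a
semiconjugacy from a topological action to a linear action on a torus. This
does not bound the dimension, because continuous maps can raise it.

To prove Theorem \ref{free} we regard the module as a sheaf on the character
torus of $\Lambda$. The sheaf is locally free at all but finitely many points,
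and we have to carry this information to the identity. On a $p$-adic polydisc,
the elements of a finite-index subgroup of $E$ have logarithms. Superrigidity
forces these to generate a finite-dimensional Lie algebra, which then contains
$\mathfrak{sl}_2$. The line through an extreme weight vector is tangent to an
analytic disc that passes through the identity and through other torsion
points. We compare the sheaf at two torsion points along this disc.

Several ingredients come from elsewhere. Dimca and Papadima \cite{dp} used
arithmetic symmetry to restrict the supports of Alexander modules, as in Lemma
\ref{ideal}. Taking logarithms of $p$-adic automorphisms is the method of Bell
and Poonen \cite{po}, which Cantat and Xie \cite{cx} applied to birational
actions of lattices. The description of connections as splittings is due to
Atiyah \cite{at}. Lemma \ref{lef} is a version of the theorems on formal
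sections of Hartshorne \cite{ha} and Peskine--Szpiro \cite{ps}, and Lemma
\ref{alg} is an elementary instance of the coherent completeness of
\cite{ahr}.

Section 2 contains the facts we need about superrigid groups and local
cohomology. Theorem \ref{free} is proved in Section 3. In Section 4 we deduce
Theorem \ref{complex}, Theorem \ref{main} and Corollary \ref{aut}.

\section{Preliminary}

Throughout, $\Lambda$ is a free abelian group of rank $N\geq2$ and
$R=\Q[\Lambda]$. We write $t^\mu\in R$ for the element $\mu\in\Lambda$, and
$\fn$ for the augmentation ideal. An action on $\Lambda$ is called strongly
irreducible if the action on $\Lambda\otimes\Q$ is. When a group $E$ acts on
$\Lambda$, an \emph{equivariant module} is a finitely generated $R$-module
with a $\Q$-linear action of $E$ such that $g(\varphi x)=g(\varphi)g(x)$.

Over a regular domain, a finitely generated module is reflexive exactly when
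it is torsion-free and satisfies Serre's condition $S_2$. Extensions of
reflexive modules are reflexive, and so is $\Hom(F',F)$ for $F$ reflexive and
$F'$ finitely generated. The kernel of a map from a reflexive module to a
torsion-free module is reflexive. Reflexivity is preserved by flat base change
and by restriction along a finite inclusion of regular domains.

The first lemma is due to Margulis \cite{ma}.

\begin{lemma}
\label{marg}A higher-rank lattice is superrigid. In each of its
finite-dimensional representations over $\Q$, the identity component of the
Zariski closure of the image is semisimple.
\end{lemma}

Indeed, modulo a finite central subgroup, the lattice is commensurable with
$\mathbf{G}(\Z)$ for a simply connected almost $\Q$-simple group $\mathbf{G}$
(\cite{ma}, Chapter IX). Each representation of a finite-index subgroup of
$\mathbf{G}(\Z)$ agrees, on a further subgroup of finite index, with an
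algebraic representation of $\mathbf{G}$ (\cite{ma}, Chapter VIII, Theorem B).
Dividing a Zariski closure by a finite normal subgroup does not change its Lie
algebra, so the lemma follows.

\begin{lemma}
\label{super}Let $\Gamma$ be superrigid.

\begin{enumerate}
\item[(i)] Each finite-index subgroup of $\Gamma$ is superrigid and has finite
abelianization.
\end{enumerate}

\noindent Suppose in addition that $\Gamma$ acts strongly irreducibly on
$\Lambda$.

\begin{enumerate}
\item[(ii)] We have $N\geq 3$. The identity component of the Zariski closure
of $\Gamma$ in $\GL(\Lambda\otimes\Q)$ is semisimple and non-trivial.

\item[(iii)] A character $\Lambda\rightarrow\mathbb{C}^\times$ with finite
$\Gamma$-orbit has finite order.

\item[(iv)] Let $E$ be an extension of $\Gamma$ by a quotient of $\Lambda$, in
which the conjugation action is induced by the given action. Then $E$ is
superrigid.
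\end{enumerate}
\end{lemma}

\begin{proof}
(i) Superrigidity passes to finite-index subgroups by induction of
representations. The group $\Z$ is not superrigid, since the matrix
$\mathrm{diag}(2,3,5,\ldots)$ generates a Zariski dense subgroup of a torus of
any prescribed dimension. So no finite-index subgroup maps onto $\Z$.

(ii) The image of $\Gamma$ is infinite. An infinite subgroup of $\GL_2(\Z)$ is
virtually a non-trivial free group, so $N\geq3$ by (i). The identity component
is irreducible, hence reductive. By (i) it has no non-trivial torus quotient.

(iii) Let $\Gamma'$ be the stabilizer of the character. The character is
trivial on all $g\mu-\mu$ with $g\in\Gamma'$ and $\mu\in\Lambda$. These
elements span a non-zero $\Gamma'$-invariant subspace, so they generate a
subgroup of finite index in $\Lambda$.

(iv) The group $E$ is finitely generated. In a representation of $E$, the
eigencharacters of $\Lambda$ form a finite invariant set. By (iii), a
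finite-index subgroup of $\Lambda$ acts unipotently, so the Zariski closure of
$\Lambda$ has dimension at most $N$. It is normal in the Zariski closure of
$E$. The quotient is a linear algebraic $\Q$-group in which the image of
$\Gamma$ is dense, and thus has bounded dimension.
\end{proof}

\begin{lemma}
\label{ideal}If a group acts strongly irreducibly on $\Lambda$, then every
non-zero invariant ideal of $R$ has finite codimension over $\Q$.
\end{lemma}

\begin{proof}
Let $\mathfrak{p}$ be a minimal prime over the ideal and
$m=\dim R/\mathfrak{p}<N$. A finite-index subgroup fixes $\mathfrak{p}$.
Consider the homomorphisms $\Lambda\rightarrow\mathbb{R}$ induced by real
valuations of the fraction field of $R/\mathfrak{p}$ that are trivial on $\Q$.
By Bieri and Groves (\cite{bg}, Theorem A), they form a finite union of
rational polyhedral cones of dimension $m$. The linear spans of these cones
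are permuted. Hence a finite-index subgroup preserves an $m$-dimensional
subspace of $\Hom(\Lambda,\Q)$, and $m=0$.
\end{proof}

In the rest of this section $k$ is a field of characteristic zero, $N\geq 3$,
\begin{equation*}
S=k[z_1,\ldots,z_N],\qquad A=k[[z_1,\ldots,z_N]],\qquad
U=\Spec A\setminus\{\fm\},
\end{equation*}
where $\fm$ is the maximal ideal of $A$. The following is Hartshorne's second
vanishing theorem (\cite{ha}, Theorem 7.5).

\begin{lemma}
\label{hart}Let $C\subset\mathbb{P}^{N-1}_k$ be a geometrically connected
closed subvariety of positive dimension. Then
$H^i(\mathbb{P}^{N-1}\setminus C;\mathcal{F})=0$ for every coherent sheaf
$\mathcal{F}$ and every $i\geq N-2$.
\end{lemma}

If $I\subset S$ is the homogeneous ideal of $C$, it follows that $H^i_I(S)=0$
for $i\geq N-1$. Therefore $H^{N-1}_I$ vanishes on all $S$-modules.

\begin{lemma}
\label{lef}Let $I$ be as above. Let $P$ be a finitely generated reflexive
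$A$-module, locally free on $U$, and let $\lambda:P\rightarrow A$ be
surjective over $U$. Suppose that for each $j\geq1$ there is a section
$\sigma_j\in H^0(U;P/I^jP)$ with $\lambda(\sigma_j)=1$. Then $\lambda$ is
surjective.
\end{lemma}

\begin{proof}
Put $K=\ker\lambda$. On $U$ the sequence $0\to K\to P\to A\to0$ is locally
split. Its class $c\in H^1(U;K)$ dies in every $H^1(U;K/I^jK)$, by hypothesis.
Since $H^0(U;P)=P$, it is enough to show that
$H^1(U;K)\rightarrow H^1(U;K/I^jK)$ is injective for large $j$. We have
$H^1(U;-)=H^2_\fm(-)$. By local duality, we must show that
\begin{equation}
\label{ext}
\varinjlim_j\ \Ext_A^{N-2}(K/I^jK,A)\longrightarrow\Ext_A^{N-2}(K,A)
\end{equation}
is onto.

Let $U'=\Spec A\setminus V(I)$, and let $J^\bullet$ be an injective resolution
of $A$. The sequence
$0\to\Gamma_IJ^\bullet\to J^\bullet\to H^0(U';J^\bullet)\to0$ is split in each
degree. Applying $\Hom_A(K,-)$ shows that the cokernel of (\ref{ext}) embeds
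in $\Ext^{N-2}_{U'}(K,\OO_{U'})$. As $K$ is locally free on $U'$ and $N\geq3$,
this group is $H^{N-2}(U';K^\ast)=H^{N-1}_I(K^\ast)=0$.
\end{proof}

\section{Equivariant modules over Laurent polynomial rings}

The main step towards Theorem \ref{free} is the following.

\begin{proposition}
\label{key}Let $E$ be a superrigid group acting strongly irreducibly on
$\Lambda$. Let $P$ be a reflexive equivariant module and
$\lambda:P\rightarrow R$ a non-zero equivariant $R$-linear map. Then
$\lambda(P)\not\subset\fn$.
\end{proposition}

In Subsection \ref{local} we give a local criterion for surjectivity, in terms
of an action of $\mathfrak{sl}_2$. The action is constructed in Subsection
\ref{padic}, and the criterion is checked in Subsection \ref{compare}.

\subsection{Formal actions of $\mathfrak{sl}_2$\label{local}}

Let $k$ have characteristic zero, and let $\fs=\mathfrak{sl}_2(k)$ with its
standard basis $e,h,f$. Fix a non-trivial representation of $\fs$ of dimension
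$N\geq3$. Choose a basis $z_1,\ldots,z_N$ such that $z_1,\ldots,z_{w+1}$ is a
weight basis of an irreducible summand of highest weight $w\geq1$, the other
$z_i$ span a complementary summand, and
\begin{equation}
\label{basis}
ez_1=0,\qquad ez_2=z_1,\qquad hz_1=wz_1.
\end{equation}
We often write $z$ for $z_1$.

A \emph{ring with coordinates} is a commutative $k$-algebra $\OO$ together
with elements $z_1,\ldots,z_N$ and commuting $k$-linear derivations
$\partial_1,\ldots,\partial_N$ such that $\partial_iz_j=\delta_{ij}$.
Morphisms are required to respect the $z_i$ and the $\partial_i$. The Lie
algebra $\fs$ acts on such a ring by the derivations
\begin{equation*}
X_a=\sum_i(az_i)\,\partial_i\qquad(a\in\fs).
\end{equation*}
An \emph{$(\OO,\fs)$-module} is an $\OO$-module with a $k$-linear action of
$\fs$ such that $a(\varphi x)=X_a(\varphi)x+\varphi\,ax$. Base change along a
morphism preserves this structure, by the rule
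$a(x\otimes\varphi)=ax\otimes\varphi+x\otimes X_a\varphi$.

The rings $S$ and $A$ are examples. Let $B$ be a commutative $k((z))$-algebra
with a derivation $b\mapsto b'$ extending $d/dz$. Then $B[[z_2,\ldots,z_N]]$
is a ring with coordinates, where $\partial_1$ differentiates the
coefficients. The natural map $A\rightarrow B[[z_2,\ldots,z_N]]$ is a
morphism.

Let $Y\subset\Spec S$ be the closure of the $\SL_2$-orbit of the point
$(1,0,\ldots,0)$, and $I\subset S$ its ideal. This point is an extreme weight
vector, so $Y$ is the cone over a rational normal curve of degree $w$. In
particular Lemma \ref{lef} applies to $I$. We will use three facts about $Y$:

\begin{enumerate}
\item[(a)] over an algebraic closure of $k$, the set $Y\setminus\{0\}$ is a
single orbit;

\item[(b)] $S/I\cong\bigoplus_{i\geq0}\mathrm{Sym}^{iw}(k^2)$ as an
$\fs$-module;

\item[(c)] at a point of $Y$ with $z_1\neq0$ and $z_2=0$, all of
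$z_3,\ldots,z_N$ vanish.
\end{enumerate}

Call an $\fs$-module \emph{locally finite} if it is a union of
finite-dimensional submodules. The action then integrates to $\SL_2$.

\begin{lemma}
\label{alg}Let $j\geq1$. The largest locally finite submodule of $A/I^jA$ is
$S/I^j$. Every finitely generated $(A,\fs)$-module $Q$ killed by $I^j$
contains a finitely generated, locally finite $(S,\fs)$-submodule $L$ with
$L\otimes_SA=Q$.
\end{lemma}

\begin{proof}
Let $W$ be a finite-dimensional $\fs$-module. Each $I^i/I^{i+1}$ is a quotient
of the tensor product of $S/I$ with a finite-dimensional module. So (b) and
the Clebsch--Gordan rule show that each irreducible module has finite
multiplicity in $W\otimes S/I^j$. The module $W\otimes A/I^jA$ is the product
of the graded pieces of $W\otimes S/I^j$. Hence all its finite-dimensional
submodules lie in $W\otimes S/I^j$. Taking $W=k$ gives the first assertion.

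The module $Q$ is the inverse limit of the finite-dimensional $\fs$-modules
$Q/\fm^iQ$. By complete reducibility, $Q$ has an $\fs$-submodule $W$ that maps
isomorphically to $Q/\fm Q$. We obtain an equivariant surjection
$W\otimes A/I^jA\rightarrow Q$. Its kernel $K$ is also an inverse limit of
finite-dimensional modules under surjective maps. So the finite-dimensional
submodules of $K$ span a dense subspace, and $K_0=K\cap(W\otimes S/I^j)$ is
dense in $K$. Submodules of a finitely generated $A$-module are closed, hence
$AK_0=K$. Take $L=(W\otimes S/I^j)/K_0$.
\end{proof}

\begin{proposition}
\label{crit}Let $P$ be a finitely generated $(A,\fs)$-module which is
reflexive and is locally free on $U$. Let $\lambda:P\rightarrow A$ be an
equivariant $A$-linear map which is surjective over $U$. Suppose that, for
some $B\neq0$ as above, the module $P\otimes_AB[[z_2,\ldots,z_N]]$ contains an
element $\sigma$ with $\fs\sigma=0$ and $\lambda(\sigma)=1$. Then $\lambda$ is
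surjective.
\end{proposition}

\begin{proof}
Fix $j\geq 1$. By Lemma \ref{lef}, it is enough to find a section of $P/I^jP$
over $U$ on which $\lambda$ is $1$. Take $L\subset P/I^jP$ as in Lemma
\ref{alg}. Then $\lambda$ maps $L$ to $S/I^j$, and we regard $\sigma$ as an
element of $L\otimes_SB[[z_2,\ldots,z_N]]$. Put
\begin{equation*}
D=k[z,z^{-1}],\qquad S'=S[z^{-1}],\qquad L'=L[z^{-1}].
\end{equation*}

\emph{Step 1: $\sigma$ lies in $L'\otimes_DB$.} By (\ref{basis}), the operator
$e$ is $D$-linear and locally nilpotent on $S'$ and $L'$, and $\tau=z_2/z_1$
satisfies $e\tau=1$. Writing $(-)^e$ for the kernel of $e$, we therefore have
\begin{equation*}
S'=S'^{\,e}[\tau],\qquad L'=\bigoplus_{i\geq0}\tau^iL'^{\,e}.
\end{equation*}
For $i\geq3$ let $u_i\in S'^{\,e}$ be the element congruent to $z_i$ modulo
$\tau$. Then $S'^{\,e}=D[u_3,\ldots,u_N]$, and the ideals
$(\tau,u_3,\ldots,u_N)$ and $(z_2,\ldots,z_N)$ of $S'$ are equal. Thus
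$B[[z_2,\ldots,z_N]]=B[[u_3,\ldots,u_N]][[\tau]]$, and on this ring
$X_e=\partial/\partial\tau$.

By (c), the finitely generated $S'^{\,e}$-module $L'^{\,e}\cong L'/\tau L'$ is
killed by a power of $(u_3,\ldots,u_N)$. So it is finitely generated over $D$,
and
\begin{equation*}
L\otimes_SB[[z_2,\ldots,z_N]]=(L'^{\,e}\otimes_DB)[[\tau]],
\end{equation*}
with $e$ acting as $\partial/\partial\tau$. Since $e\sigma=0$, we get
$\sigma\in L'^{\,e}\otimes_DB$. The polynomials in $\tau$ form the
$\fs$-submodule $L'\otimes_DB$, on which
\begin{equation}
\label{action}
a(x\otimes b)=ax\otimes b+(az_1)x\otimes b'.
\end{equation}
The same description holds for $S/I^j$ in place of $L$. Hence the equation
$\lambda(\sigma)=1$ holds in $(S'/I^jS')\otimes_DB$.

\emph{Step 2: removing $B$.} The module $L'^{\,e}$ is graded by the
eigenvalues of $h$, which are integers, and $z$ has degree $w\neq0$. A
finitely generated graded $D$-module is free on homogeneous elements. Let
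$x_1,\ldots,x_r$ be such a basis, with $hx_i=w_ix_i$, and write
$\sigma=\sum x_i\otimes y_i$. By (\ref{action}), the equation $h\sigma=0$
says that $zy_i'=-(w_i/w)y_i$.

For $q\in\Q$ let $B_q=\{b\in B:zb'=qb\}$, and let $B_\ast=\bigoplus_qB_q$.
This is a $D$-submodule of $B$ which is stable under the derivation and
contains $1$ and all the $y_i$. Choose a $k$-linear map
$\pi_0:B_0\rightarrow k$ with $\pi_0(1)=1$. Define $\pi:B_\ast\rightarrow D$
by
\begin{equation*}
\pi(z^mb)=z^m\pi_0(b)\quad(m\in\Z,\ b\in B_0),\qquad
\pi(B_q)=0\quad(q\notin\Z).
\end{equation*}
Then $\pi$ is $D$-linear and commutes with $d/dz$. The modules $L'$ and
$S'/I^jS'$ are free over $D$, so the equations satisfied by $\sigma$ already
hold with $B_\ast$ in place of $B$. By (\ref{action}), the map $1\otimes\pi$
commutes with $\fs$. It also commutes with $\lambda$. Therefore
$\sigma_j=(1\otimes\pi)\sigma\in L'$ satisfies $\fs\sigma_j=0$ and
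$\lambda(\sigma_j)=1$.

\emph{Step 3: removing the pole.} Let $\mathfrak{a}$ be the ideal of those
$\varphi\in S$ for which $\varphi\sigma_j$ lies in the image of $L$. It
contains $I^j$ and a power of $z$. It is stable under $\fs$, because
$X_a(\varphi)\sigma_j=a(\varphi\sigma_j)$. Its zero set is thus a proper
$\SL_2$-invariant closed subset of $Y$, and lies in $\{0\}$ by (a).

The associated primes of $L$ and of $S/I^j$ are $\SL_2$-invariant. By (a),
each is $I$ or $(z_1,\ldots,z_N)$. So the $z$-power torsion of these modules
is supported at the origin. It follows that $\sigma_j$ extends to a section of
$L$ over $\Spec S\setminus\{0\}$, still with $\lambda(\sigma_j)=1$. Its
pull-back to $U$ is the required section.
\end{proof}

\subsection{The $p$-adic Lie algebra\label{padic}}

Let $E$, $P$ and $\lambda$ be as in Proposition \ref{key}, and write
$\beta:E\rightarrow\GL(\Lambda)$ for the action. By Lemma \ref{super}, we have
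$N\geq3$, and the identity component $\mathbf{H}$ of the Zariski closure of
$\beta(E)$ is a non-trivial semisimple $\Q$-group.

Let $x_1,\ldots,x_b$ generate $P$. Since $E$ is finitely generated, there is
an integer $d\geq1$ such that $P_0=\sum R_0x_i$ is $E$-invariant, where
$R_0=\Z[1/d][\Lambda]$. Choose an odd prime $p\nmid d$ which splits completely
in a number field over which $\mathbf{H}$ splits. Put $k=\Q_p$, so that
$\mathbf{H}$ is split over $k$.

By Lemma \ref{ideal}, the ideal $\lambda(P)$ vanishes at only finitely many
characters $\Lambda\rightarrow\bar k^\times$. Fix $r\geq1$ such that
\begin{equation}
\label{good}
\lambda(P)\text{ vanishes at no character of order exactly }p^r.
\end{equation}
Let $\zeta\in\bar k$ be a primitive $p^r$-th root of unity and
$\rho=|\zeta-1|$. Then $1/p<\rho<1$.

Let $t_1,\ldots,t_N\in R$ correspond to a basis of $\Lambda$, and put
$s_i=t_i-1$. Let $\OO$ be the ring of functions on the closed polydisc of
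radius $\rho$ about the identity:
\begin{equation*}
\OO=\Big\{\sum_\alpha c_\alpha s^\alpha:\ c_\alpha\in k,\
|c_\alpha|\rho^{|\alpha|}\rightarrow0\Big\},\qquad
\Big\Vert\sum c_\alpha s^\alpha\Big\Vert=\max|c_\alpha|\rho^{|\alpha|}.
\end{equation*}
This affinoid algebra is a Noetherian domain, flat over $R$. We have
$\Vert t^\mu-1\Vert\leq\rho$ for all $\mu\in\Lambda$. So the action of $E$ on
$R$ extends to an isometric action on $\OO$, and $z_\mu=\log t^\mu$ belongs to
$\OO$. We extend $\mu\mapsto z_\mu$ linearly to $\Lambda_k=\Lambda\otimes k$.

For $v\in\Hom(\Lambda,k)$, let $\partial_v$ be the continuous derivation with
$\partial_vt^\mu=v(\mu)t^\mu$. Then $\partial_vz_\mu=v(\mu)$. Any basis
$\mu_i$ of $\Lambda_k$, with dual basis $v_i$, makes $\OO$ a ring with
coordinates $z_i=z_{\mu_i}$ and $\partial_i=\partial_{v_i}$. For
$a\in\mathfrak{gl}(\Lambda_k)$, the derivation $X_a=\sum z_{a\mu_i}\partial_i$
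is the unique continuous $k$-derivation with $X_az_\mu=z_{a\mu}$ for all
$\mu$.

Put $P_\OO=P\otimes_R\OO$. This module is torsion-free by flatness. It is a
Banach space for the quotient norm defined by the generators $x_i$, and $E$
acts on it semilinearly.

\begin{lemma}
\label{lie}There is a subalgebra $\fs\cong\mathfrak{sl}_2(k)$ of
$\mathfrak{gl}(\Lambda_k)$ and an $(\OO,\fs)$-module structure on $P_\OO$ for
which $\lambda:P_\OO\rightarrow\OO$ is equivariant.
\end{lemma}

\begin{proof}
Choose $m$ with $\rho^m\leq p^{-2}$, and let $J=p^2R_0+(\fn\cap R_0)^m$. This
ideal is $E$-invariant, and its elements have norm at most $p^{-2}<\rho/p$.
The groups $R_0/J$ and $P_0/JP_0$ are finite. Let $E_1$ be the finite-index
subgroup of $E$ that acts trivially on both.

Let $g\in E_1$. From $\Vert gs_i-s_i\Vert\leq\rho/p$ we get
$\Vert g-1\Vert\leq1/p$ on $\OO$. The identity
\begin{equation*}
(g-1)\sum\varphi_ix_i=\sum(g\varphi_i-\varphi_i)\,gx_i+\sum\varphi_i\,(gx_i-x_i)
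\end{equation*}
gives the same bound on $P_\OO$. Hence on both spaces the series
\begin{equation*}
\log g=\sum_{i\geq1}\frac{(-1)^{i-1}}{i}(g-1)^i
=\lim_{i\rightarrow\infty}\frac{g^{p^i}-1}{p^i}
\end{equation*}
converges in operator norm, and $\exp(\log g)=g$. The limit formula shows that
$\log g$ is a derivation of $\OO$. Since $gz_\mu=z_{\beta(g)\mu}$, this
derivation is $X_a$ with $a=\log\beta(g)$. The limit formula also shows that
the operator $\ell=\log g$ on $P_\OO$ satisfies
\begin{equation}
\label{leib}
\ell(\varphi x)=X_a(\varphi)x+\varphi\,\ell x,\qquad
\lambda(\ell x)=X_a\lambda(x).
\end{equation}

Let $\fl$ be the Lie algebra over $k$ generated by these operators on $P_\OO$.
Each $\ell\in\fl$ satisfies (\ref{leib}) for a unique $a$, and $\ell\mapsto a$
is a homomorphism of Lie algebras
$\fl\rightarrow\mathrm{Lie}(\mathbf{H})\otimes k$.

We claim that $\fl$ is finite-dimensional. It acts on
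$P_\OO/\fn^iP_\OO=(P/\fn^iP)\otimes k$. Let $\mathbf{H}_i$ be the Zariski
closure of $E$ in $\GL(P/\fn^iP)$. For $g\in E_1$, the one-parameter group
$\{\exp(c\log g):c\in\Z_p\}$ lies in $\mathbf{H}_i(k)$. So $\fl$ acts through
$\mathrm{Lie}(\mathbf{H}_i)\otimes k$. As $E$ is superrigid, there is a
constant $C$ with $\dim\mathbf{H}_i\leq C$ for all $i$. By Krull's theorem,
$\bigcap_i\fn^iP_\OO=0$. Hence any finite-dimensional subspace of $\fl$ acts
faithfully on $P_\OO/\fn^iP_\OO$ for large $i$, and $\dim\fl\leq C$.

The image of $\fl$ in $\mathrm{Lie}(\mathbf{H})\otimes k$ is non-zero, because
$\beta(E_1)\neq1$. It is normalized by $\beta(E_1)$, whose Zariski closure
contains $\mathbf{H}$. It is therefore a non-zero ideal of a split semisimple
Lie algebra, and contains a subalgebra $\fs\cong\mathfrak{sl}_2(k)$. By Levi's
theorem, $\fs$ lifts to a subalgebra of $\fl$.
\end{proof}

\subsection{Comparison of two torsion points\label{compare}}

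\begin{proof}[Proof of Proposition \protect\ref{key}]
Take $\fs$ from Lemma \ref{lie}, and choose the coordinates $z_1,\ldots,z_N$
on $\OO$ as in Subsection \ref{local}. After multiplying all of them by one
constant, we may assume that the dual vector $v=v_1$ maps $\Lambda$ into
$\Z_p$ but not into $p\Z_p$.

Let $\OO_1$ be the ring of functions on the disc $|t-1|\leq\rho$ in one
variable, with the derivation $t\,d/dt$ and the element $z=\log t$. The
substitution $t^\mu\mapsto t^{v(\mu)}$ defines a continuous homomorphism
$c:\OO\rightarrow\OO_1$. It satisfies
\begin{equation*}
c(z_1)=z,\qquad c(z_i)=0\quad(i\geq2),\qquad c\circ\partial_1=t\frac{d}{dt}\circ c.
\end{equation*}

Let $\omega\in\{1,\zeta\}$. The character $\chi_\omega(\mu)=\omega^{v(\mu)}$
is a point of the polydisc. All the $z_i$ vanish at it, since the logarithm of
a root of unity is zero. Hence Taylor expansion
\begin{equation*}
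\iota_\omega:\OO\longrightarrow A_\omega=k(\omega)[[z_1,\ldots,z_N]],\qquad
\iota_\omega(\varphi)=\sum_\alpha(\partial^\alpha\varphi)(\chi_\omega)\,
\frac{z^\alpha}{\alpha!},
\end{equation*}
is a morphism of rings with coordinates. Note that $A_1=A$. In the same way,
Taylor expansion at $t=\omega$ gives a homomorphism
$j_\omega:\OO_1\rightarrow k(\omega)((z))$, which sends $z$ to $z$ and carries
$t\,d/dt$ to $d/dz$. It is injective, because a non-zero function on the disc
vanishes to finite order at each point. Put
\begin{equation*}
B=k((z))\otimes_{\OO_1}k(\zeta)((z)),
\end{equation*}
with the derivation induced by the two factors. This ring is non-zero, being a
tensor product of two fields over the fraction field of $\OO_1$.

For a multi-index $\alpha=(0,\alpha_2,\ldots,\alpha_N)$, the coefficient of
$z_2^{\alpha_2}\cdots z_N^{\alpha_N}$ in $\iota_\omega(\varphi)$ is
$j_\omega(c(\partial^\alpha\varphi))/\alpha!$. So the following square of
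rings with coordinates commutes:
\begin{equation}
\label{square}
\begin{array}{ccc}
\OO & \overset{\iota_\zeta}{\longrightarrow} & A_\zeta \\
{\scriptstyle\iota_1}\big\downarrow &  & \big\downarrow \\
A & \longrightarrow & B[[z_2,\ldots,z_N]].
\end{array}
\end{equation}

The character $\chi_\zeta$ has order $p^r$. By (\ref{good}), the map $\lambda$
is surjective on $P_\zeta=P_\OO\otimes_\OO A_\zeta$. The maximal ideal of
$A_\zeta$ is $\fs$-stable, so $P_\zeta$ and $A_\zeta$ are inverse limits of
finite-dimensional $\fs$-modules. The canonical projections onto the
invariants pass to the limits and commute with $\lambda$. Projecting a
preimage of $1$, we obtain $\sigma\in P_\zeta$ with $\fs\sigma=0$ and
$\lambda(\sigma)=1$.

Now let $\widehat P=P_\OO\otimes_\OO A=P\otimes_RA$. By (\ref{square}), the
image of $\sigma$ is an invariant element of
$\widehat P\otimes_AB[[z_2,\ldots,z_N]]$ on which $\lambda$ is $1$.

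The ring $A$ is flat over $R$, and $\fn A=\fm$. So $\widehat P$ is reflexive,
and $U$ maps to non-closed points of $\Spec R$. The locus where $P$ is not
locally free and the zero set of $\lambda(P)$ are proper invariant closed
sets. By Lemma \ref{ideal} they consist of closed points. Thus $\widehat P$ is
locally free on $U$, and $\lambda$ is surjective over $U$. Proposition
\ref{crit} shows that $\lambda(\widehat P)=A$. Hence
$\lambda(P)\not\subset\fn$.
\end{proof}

\subsection{Connections}

\begin{proof}[Proof of Theorem \protect\ref{free}]
Let $F$ be a reflexive equivariant module. We first show that the localization
$F_\fn$ is free. Let $F^{(1)}=F\oplus(F\otimes_\Z\Lambda)$, with the
$R$-module structure
\begin{equation*}
t^\mu\cdot(x,y)=(t^\mu x,\ t^\mu y+t^\mu x\otimes\mu)
\end{equation*}
and the natural action of $E$. There is an exact sequence of equivariant
modules
\begin{equation}
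\label{atiyah}
0\longrightarrow F\otimes_\Z\Lambda\longrightarrow F^{(1)}
\overset{q}{\longrightarrow}F\longrightarrow0,
\end{equation}
so $F^{(1)}$ is reflexive. Define
\begin{equation*}
P=\{(\varphi,\sigma)\in R\oplus\Hom_R(F,F^{(1)}):\ q\sigma=\varphi\cdot\mathrm{id}_F\},
\qquad\lambda(\varphi,\sigma)=\varphi.
\end{equation*}
The module $P$ is the kernel of an equivariant map between reflexive modules,
so it is reflexive and equivariant. The map $\lambda$ is equivariant. It is
non-zero, because (\ref{atiyah}) splits over the fraction field of $R$. By
Proposition \ref{key}, the sequence (\ref{atiyah}) splits after localization
at $\fn$.

A splitting has the form $x\mapsto(x,\nabla x)$. For each
$v\in\Hom(\Lambda,\Q)$, the map $\nabla_v=(1\otimes v)\nabla$ on $F_\fn$
satisfies $\nabla_v(\varphi x)=(\partial_v\varphi)x+\varphi\nabla_vx$. Let
$y_1,\ldots,y_m$ be a minimal generating set of $F_\fn$. Suppose there is a
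non-trivial relation $\sum\varphi_iy_i=0$, and choose one for which the
minimal $\fn$-adic order $\nu$ of the coefficients is least. Then $\nu\geq1$.
Since the characteristic is zero, applying a suitable $\nabla_v$ gives a
relation of order $\nu-1$. This contradiction shows that $F_\fn$ is free.

By Lemma \ref{ideal} and Lemma \ref{super}(iii), the points where $F$ is not
locally free are finitely many characters of finite order. Let $d$ be a common
multiple of their orders. Then $F$ is also a reflexive equivariant module over
$\Q[d\Lambda]$, so it is free at the augmentation ideal of that ring. Hence
$F$ has depth $N$ at each maximal ideal of $R$ above this ideal, and is free
there by the Auslander--Buchsbaum formula. These maximal ideals include all
characters of order dividing $d$. Thus $F$ is projective. Finitely generated
projective modules over a Laurent polynomial ring over a field are free, by
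Swan \cite{sw}.
\end{proof}

\section{Actions of lattices on manifolds}

Let $\Gamma$, $X$ and $N$ be as in Theorem \ref{complex}, and let
$V\subset H^1(X;\Q)$ be the given subrepresentation. Let $\Lambda$ be the
image of $\pi_1(X)$ in the dual space $V^\ast$. It is free abelian of rank
$N$, and $\Gamma$ acts on it strongly irreducibly. Let $\widetilde X$ be the
corresponding cover of $X$. Its rational cellular chain complex $C$ is a
bounded complex of finitely generated free $R$-modules. We write
$H_q=H_q(\widetilde X;\Q)$. The following is a more precise form of Theorem
\ref{complex}.

\begin{theorem}
\label{cover}In this situation:

\begin{enumerate}
\item[(i)] for each $q$ there is an $R$-linear map from $H_q$ to a finitely
generated free module, whose kernel and cokernel are finite-dimensional over
$\Q$;

\item[(ii)] either $H_N(X;\Q)\neq0$, or $H_{N-1}(\widetilde X;\Q)$ has
positive rank over $R$.
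\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $g\in\Gamma$ be represented by a self-equivalence of $X$. It preserves
the kernel of $\pi_1(X)\rightarrow\Lambda$, so it lifts to $\widetilde X$. A
lift induces an automorphism $\phi$ of $\bigoplus_qH_q$ with
$\phi(t^\mu x)=t^{g\mu}\phi(x)$. Changing the lift, or the representative,
multiplies $\phi$ by some $t^\mu$. The pairs $(g,\phi)$ therefore form a group
$E$, which is an extension of $\Gamma$ by a quotient of $\Lambda$. By Lemma
\ref{super}(iv), it is superrigid.

Each $H_q$ is an equivariant module for $E$, and so is its double dual $F_q$
over $R$. By Theorem \ref{free}, the module $F_q$ is free. The kernel and
cokernel of $H_q\rightarrow F_q$ are equivariant torsion modules. Their
annihilators are non-zero invariant ideals, so they are finite-dimensional by
Lemma \ref{ideal}.

(ii) By (i), we have $H^i_\fn(H_q)\cong H^i_\fn(F_q)$ for $i\geq2$. This group
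vanishes unless $i=N$ and $H_q$ has positive rank. Consider the spectral
sequence for the local cohomology of the complex $C$,
\begin{equation*}
E_2^{i,-q}=H^i_\fn(H_q)\Longrightarrow H^{i-q}_\fn(C).
\end{equation*}
As $\widetilde X$ is connected, $E_2^{0,0}=H^0_\fn(R/\fn)=\Q$. No differential
enters this term. The differential $d_i$ $(i\geq2)$ leaving it takes values in
a subquotient of $H^i_\fn(H_{i-1})$.

Suppose that $H_{N-1}$ has rank zero. Then all these targets vanish, so
$H^0_\fn(C)\neq0$. Since $C$ consists of free modules and $H^i_\fn(R)=0$ for
$i\neq N$, we have
\begin{equation*}
H^0_\fn(C)\cong H_N\big(C\otimes_RH^N_\fn(R)\big).
\end{equation*}
The module $H^N_\fn(R)$ is a directed union of finite-length modules, all of
whose composition factors are $R/\fn$. Hence
$H_N(X;\Q)=H_N(C\otimes_RR/\fn)$ is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \protect\ref{complex}]
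Both alternatives in Theorem \ref{cover}(ii) imply that $\dim X\geq N-1$.
Suppose that $X$ is homotopy equivalent to a manifold $M$. The first
alternative gives $\dim M\geq N$ at once. The cover of $M$ corresponding to
$\widetilde X$ is connected and non-compact, so its homology vanishes in all
degrees $\geq\dim M$. The second alternative therefore gives $N-1<\dim M$.
\end{proof}

\begin{proof}[Proof of Theorem \protect\ref{main}]
Let $\Gamma$ have a homotopy action on a connected finite complex $X$, with
infinite image in $\Aut(H_1(X;\Z))$. The kernel of
$\Aut(H_1(X;\Z))\rightarrow\GL(H_1(X;\Q))$ is finite, so the image on
$H^1(X;\Q)$ is infinite too. Pass to a finite-index subgroup whose Zariski
closure $\mathbf{H}$ in $\GL(H^1(X;\Q))$ is connected. By Lemma \ref{marg},
the group $\mathbf{H}$ is semisimple, and it is non-trivial. So $H^1(X;\Q)$
has an irreducible summand $V$ on which $\mathbf{H}$ acts non-trivially.

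Every further subgroup of finite index is Zariski dense in $\mathbf{H}$, so
$V$ is strongly irreducible. The action on $V$ has infinite image and
preserves the lattice $V\cap H^1(X;\Z)$. Hence $\dim V\geq N(\Gamma)\geq2$.
Theorem \ref{complex} now gives
\begin{equation}
\label{bounds}
\dim X\geq N(\Gamma)-1,\qquad\dim M\geq N(\Gamma)
\end{equation}
for every manifold $M$ homotopy equivalent to $X$. A compact topological
manifold has the homotopy type of a finite complex (West \cite{we}), so the
first assertion follows. For the second, a non-trivial algebraic
representation of $\SL_n$ has dimension at least $n$. By superrigidity,
$N(\Gamma)=n$ when $\Gamma$ has finite index in $\SL_n(\Z)$.
\end{proof}

\begin{proof}[Proof of Corollary \protect\ref{aut}]
Choose a characteristic subgroup $\pi'$ of finite index in $\pi$ which is
residually torsion-free nilpotent. The homomorphism
$\Gamma\rightarrow\Aut(\pi')$ gives a homotopy action on a finite cover of the
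given complex or manifold. By (\ref{bounds}), some finite-index subgroup
$\Gamma'$ acts trivially on $H_1(\pi';\Q)$. We may assume that it also acts
trivially on $\pi/\pi'$.

Let $\pi'_c$ be the largest torsion-free nilpotent quotient of $\pi'$ of class
at most $c$. The group $\Gamma'$ acts unipotently on the rational Lie algebra
of $\pi'_c$. Its image in $\Aut(\pi'_c)$ is thus torsion-free nilpotent, and
is trivial by Lemma \ref{super}(i). As this holds for all $c$, the group
$\Gamma'$ acts trivially on $\pi'$. The automorphisms of $\pi$ that are
trivial on both $\pi'$ and $\pi/\pi'$ form an abelian group. By Lemma
\ref{super}(i) again, the image of $\Gamma'$ in $\Aut(\pi)$ is finite.
\end{proof}

\end{document}
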